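\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\def\H{\mathcal H}
\def\R{\mathbb R}
\def\U{\mathcal U}
\def\PHI{\mathbf\Phi}
\def\e{\varepsilon}
\def\de{\delta}
\def\om{\omega}
\def\pa{\partial}
\def\cl{{\rm cl}}
\def\osc{\mathbf{osc}}
\def\ex{\mathbf e}
\def\Lip{{\rm Lip}}
\def\cc{\subset\subset}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Singular sets without ellipticity]{Effective dimensional estimates for singular sets in non-elliptic geometric variational problems with free boundaries}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that singular sets of almost-minimizers of elliptic surface energies in $\R^n$ have Minkowski dimension at most $n-3-\eta$, up to the free boundary, with $\eta$ polynomial in the ellipticity bounds. If regularity is understood in the Lipschitz sense, the same estimate holds for $C^{1,1}$ integrands with a power-type modulus of convexity, whose Hessian may degenerate. For these integrands we obtain $C^1$-regularity everywhere when $n=3$.
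\end{abstract}

\maketitle

\section{Introduction}

In \cite{DPM17}, continuing the analysis of capillarity problems started in \cite{DPM15}, De Philippis and Maggi proved that free boundaries of almost-minimizers of uniformly elliptic integrands of class $C^{2,1}$ are regular outside an $\H^{n-3}$-null set. Theorem \ref{thm main} below strengthens this result in two directions. It lowers the dimension bound by a power of the ellipticity constant, in the Minkowski sense. It also shows that such a bound survives when ellipticity is dropped.

In the interior, $\H^{n-3}$-negligibility is due to Schoen, Simon and Almgren \cite{SSA77}, and was extended by Figalli \cite{Fig17} to uniformly elliptic integrands of class $C^{1,1}$. As noted in \cite{DPM17}, a compactness argument of Almgren \cite[Section 5]{Whi86} turns $n-3$ into $n-3-\e$ for some $\e>0$, but it gives no lower bound on $\e$. A more quantitative gain of this kind was recently obtained for quasilinear Alt--Caffarelli problems in \cite{DRNY26}. For isotropic capillarity, where a monotonicity formula is available, better bounds are known \cite{CEL24}. For general integrands Morgan's cone \cite{Mor91} shows that one cannot go below $n-4$. Whether $n-4$ is the correct bound is an open problem, see \cite{DR26}, and we do not settle it: our gain tends to zero as the structural constants degenerate.

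Much less is known without ellipticity. Planar minimizers of general convex integrands are studied in \cite{ANP02}. For strictly convex non-parametric integrals, De Silva and Savin \cite{DSS10} proved $C^1$-regularity of Lipschitz minimizers in two variables under conditions on the degeneracy set, while Mooney \cite{Moo20} constructed a Lipschitz minimizer in four variables which is not $C^1$. Lipschitz graphicality is thus the natural notion of regularity here. We are not aware of an earlier partial regularity theorem of this kind in dimension $n\ge3$, even in the interior, for the following class. Throughout the paper $n\ge 3$, $A\subset\R^n$ is open, and $H$ is either $\{x_1>0\}$ or $\R^n$.

\begin{definition}[Integrands of power type]
Let $\lambda\ge1$ and $1\le q\le2\le p<\infty$. A convex, positively one-homogeneous function $\Phi$ on $\R^n$ belongs to $\U_*(\lambda,p,q)$ if
\begin{gather}
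\label{bounds} 1/\lambda\le\Phi(\nu)\le\lambda\,,\\
\label{convex} \Phi(\nu')-\xi\cdot\nu'\ge|\nu'-\nu|^p/\lambda\,,\\
\label{smooth} \Phi(\nu+w)+\Phi(\nu-w)-2\Phi(\nu)\le2\lambda\,|w|^q\,,
\end{gather}
for all unit vectors $\nu,\nu'$, all $\xi$ in the subdifferential $\pa\Phi(\nu)$, and all $|w|\le1/2$. We write $\Phi\in\U(\lambda,p,q)$ if $\Phi(x,\cdot)\in\U_*(\lambda,p,q)$ for each $x\in A\cap\cl(H)$ and, for some $\ell\ge0$ and $\beta\in(0,1]$,
\[
|\Phi(x,\nu)-\Phi(y,\nu)|\le\ell\,|x-y|^\beta\,|\nu|\,.
\]
\end{definition}

For $q=1$, \eqref{smooth} follows from \eqref{bounds} and is no restriction. The energy of $E$ in $G$ is $\PHI(E;G)=\int_{G\cap\pa^*E}\Phi(x,\nu_E)\,d\H^{n-1}$, with the notation of \cite{Mag12} for sets of finite perimeter.

\begin{definition}[Almost-minimizers, \cite{DPM17}]
Let $\Lambda\ge0$ and $r_0>0$. A set $E\subset H$ of locally finite perimeter in $A$ is a \emph{$(\Lambda,r_0)$-minimizer of $\PHI$ in $(A,H)$} if
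\[
\PHI(E;H\cap W)\le\PHI(F;H\cap W)+\Lambda\,|E\Delta F|
\]
for every open $W\cc A$ of diameter less than $2r_0$ and every $F\subset H$ with $E\Delta F\cc W$.
\end{definition}

\begin{remark}\label{rmk elliptic}
The regular elliptic integrands of \cite{DPM17} with constant $\lambda$ belong to $\U(2\lambda,2,2)$. Indeed, they are Lipschitz in $x$, they satisfy \eqref{bounds}, and the eigenvalues of $\nabla^2\Phi(\nu)$ on $\nu^\perp$ lie in $[1/\lambda,\lambda]$. The upper bound gives \eqref{smooth}. Along a great circle issuing from $\nu$, the left-hand side $g(t)$ of \eqref{convex} satisfies $g''+g\ge1/\lambda$ and $g(0)=g'(0)=0$. Hence $g(t)\ge(1-\cos t)/\lambda=|\nu'-\nu|^2/2\lambda$ on $[0,\pi]$.
\end{remark}

\begin{remark}
The norm $(\sum_i|\nu_i|^m)^{1/m}$, $1<m<\infty$, is admissible with $p=\max\{m,2\}$ and $q=\min\{m,2\}$; see \cite[Section 1.e]{LT79}. Any convex integrand which is positive and real analytic on the sphere is strictly convex, and so is admissible with $q=2$ and some $p$, by the {\L}ojasiewicz inequality. Conditions \eqref{convex} and \eqref{smooth} are unaffected by adding a linear function to $\Phi$, which is how a wetting energy on $\pa H$ enters the problem.
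\end{remark}

Given an almost-minimizer $E$, we put $\mu=\H^{n-1}\llcorner(H\cap\pa^*E)$ and $\nu=\nu_E$, and we let $M$ be the support of $\mu$ in $A$. As in \cite{DPM17}, the \emph{singular set} $\Sigma_A(E)$ consists of the points of $M$ near which $M$ is not a $C^1$-manifold with boundary contained in $\pa H$. We call $x\in M$ a \emph{Lipschitz point} if, near $x$, $E$ is equivalent to the intersection of $H$ with the subgraph of a Lipschitz function in some direction $e$, where $e\in\pa H$ if $x\in\pa H$. The other points of $M$ form a relatively closed set $\Sigma^\Lip_A(E)$. We write $I_r(S)$ for the $r$-neighborhood of $S$.

\begin{theorem}\label{thm main}
Let $\Phi\in\U(\lambda,p,q)$, let $E$ be a $(\Lambda,r_0)$-minimizer of $\PHI$ in $(A,H)$, and let $K\subset A$ be compact.
\begin{itemize}
\item[(i)] If $q>1$, then there is $N=N(n,p,q)$ such that
\[
|I_r(K\cap\Sigma^\Lip_A(E))|=O(r^{1+q+\eta})\quad\text{as }r\to0^+\,,\qquad\eta=(2\lambda)^{-N}\,.
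\]
If $q=1$, the upper Minkowski dimension of $K\cap\Sigma_A^\Lip(E)$ is at most $n-2$.
\item[(ii)] If $q>1$, then at $\H^{n-1-q}$-a.e. $x\in M$ the normal has a limit $\nu(x)$ along $H\cap\pa^*E$, and $\nabla\Phi(x,\nu(x))\cdot e_1=0$ when $x\in\pa H$. If $n=3$ and $q=2$, then $\Sigma_A(E)=\emptyset$.
\item[(iii)] If $p=q=2$, then $\Sigma_A(E)\subset\Sigma_A^\Lip(E)$. Thus the upper Minkowski dimension of $K\cap\Sigma_A(E)$ is at most
\[
n-3-(2\lambda)^{-N(n)}\,.
\]
\end{itemize}
\end{theorem}

By Remark \ref{rmk elliptic}, statement (iii) contains the main theorem of \cite{DPM17}. That theorem is not used in the proof, nor is any earlier $\e$-regularity theorem.

The proof rests on two propositions, for which we need some terminology. \emph{From now on $N$ denotes positive exponents depending only on $n$ and $p$, while $C$ and $1/c$ denote positive constants bounded by $(2\lambda)^N$.} They may change from line to line. We fix
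\[
\gamma=1/(2\lambda^2)\,.
\]
A ball $B_{x,r}\cc A$ with $x\in\cl(H)$ is \emph{$\kappa$-small} if $r<r_0$ and $\ell(2r)^\beta+\Lambda r\le\kappa$. It is an \emph{interior ball} if it lies in $H$, in which case we set $V=\R^n$. It is a \emph{boundary ball} if $x\in\pa H$, in which case we set $V=\pa H$. In both cases we define
\[
\osc(x,r)=\inf_{\mathbf n}\ \frac1{r^{n-1}}\int_{B_{x,r}}|\nu-\mathbf n|^p\,d\mu\,,
\]
where $\mathbf n$ ranges over the Borel unit vector fields invariant under translations by $V$. Thus $\mathbf n$ is constant for interior balls, and is a function of $x_1$ for boundary balls. A unit vector $Y$ is a \emph{Young normal} of $\Phi_0\in\U_*(\lambda,p,q)$ if $\pa\Phi_0(Y)\cap V\ne\emptyset$. For interior balls this is no condition.

\begin{proposition}\label{prop eps}
There is $N$ with the following property. For every $s\in(0,\gamma]$ there is $\kappa=\kappa(n,\lambda,p,\beta,s)>0$ such that, if $B_{x,r}$ is a $\kappa$-small interior or boundary ball and
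\[
\osc(x,r)\le\e:=s^N\,,
\]
then $|\nu-Y|\le s$ on $B_{x,\e r}\cap H\cap\pa^*E$ for some Young normal $Y$ of $\Phi(x,\cdot)$.
\end{proposition}

\begin{proposition}\label{prop translation}
Let $B_{x,1}$ be a $\kappa$-small interior or boundary ball, $\kappa\le c$. Let $\zeta\in C^1_c(B_{x,1};[0,1])$ satisfy $|\nabla\zeta|\le1/(8r)$, and let $y_i\in x+V$ be points at mutual distance at least $r$ such that $\zeta=1$ on each $B_{y_i,r}$. Then
\[
r^{n-1}\sum_i\osc(y_i,r)\le C\,r^q\int|\nabla\zeta|^q\,d\mu+C\kappa\,.
\]
\end{proposition}

Section \ref{section proofs} contains the proofs of the two propositions, followed by that of Theorem \ref{thm main}. Some facts which do not involve minimality are gathered in the appendix.

Let us indicate the ideas involved. Proposition \ref{prop eps} does not use \eqref{smooth}, and there is no linearized equation at our disposal. Instead we compare $E$ with its monotone rearrangements in directions almost tangent to $M$. The energy saved by these competitors controls the set where $\nu$ leaves a given cone, and the cost of localizing them is superlinear in the size of that set. This leads to an iteration of De Giorgi type. The rearrangement itself is classical, see \cite[Chapter 14]{Giu84}. Passing from monotonicity at large scales to full monotonicity, while slightly narrowing a cone of directions, is an idea of Caffarelli \cite{Caf89}. A De Giorgi iteration on the tilt was used by Bellettini \cite{Bel25} for stable minimal hypersurfaces.

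Proposition \ref{prop translation} replaces the stability inequality of \cite{SSA77,DPM17}. As in the work of Savin and Valdinoci \cite{SV13} and of Cinti, Serra and Valdinoci \cite{CSV19} on nonlocal perimeters, we compare $E$ with its cut-off translates. Here we average the translates and estimate the defect in Jensen's inequality. No prior information on the singular set is needed, so the continuity argument in the space of integrands of \cite{SSA77,DPM17} is avoided and all constants are effective.

\section{Proofs}\label{section proofs}

The class of almost-minimizers and the notion of $\kappa$-small ball are invariant under rescaling, so we usually normalize the ball under consideration to $B=B_1$, where $B_r=B_{0,r}$. For interior balls this moves $\pa H$ outside $B$, where it plays no role. A ball of radius $r$ contained in a $\kappa$-small ball $B$ and centered in $\cl(H)$ is $\kappa r^\beta$-small. We call $\Phi_0\in\U_*(\lambda,p,q)$ a \emph{frozen integrand} if $|\Phi(x,\cdot)-\Phi_0|\le\kappa$ on the unit sphere for all $x\in B\cap H$. An example is $\Phi(0,\cdot)$. We denote by $\xi(\nu)$ the element of least norm of $\pa\Phi_0(\nu)$; it is a Borel function of $\nu$, and $\xi(\nu)\cdot\nu=\Phi_0(\nu)$.

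We write $v^\top$ for the orthogonal projection of $v$ onto $V$. Let $V=\pa H$ and let $\om\in V$ be a unit vector. By \eqref{bounds} and \eqref{convex}, $a\mapsto\Phi_0(\om+ae_1)$ has a unique minimum point $a$, and $|\om+ae_1|\le\lambda^2$. The Young normals are precisely the resulting vectors
\begin{equation}\label{young}
Y(\om)=\frac{\om+ae_1}{|\om+ae_1|}\,,\qquad\text{and they satisfy}\quad|Y(\om)^\top|\ge2\gamma\,.
\end{equation}
Finally, $E^+$ and $E^-$ are the supports of the Lebesgue measure restricted to $E$ and to $H\setminus E$, so that $M\subset E^+\cap E^-$. We first record some standard consequences of minimality.

\begin{lemma}\label{lemma comparison}
Let $B$ be a $\kappa$-small interior or boundary ball, $\kappa\le c$, and let $\Phi_0$ be a frozen integrand. If $B_{y,r}\subset B$, then $\mu(B_{y,r})\le Cr^{n-1}$, and
\begin{equation}\label{density}
|B_{y,r}\cap E|\ge cr^n\ \text{ if }y\in E^+\,,\qquad|B_{y,r}\cap H\setminus E|\ge cr^n\ \text{ if }y\in E^-\,.
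\end{equation}
If $u\in BV(B\cap H;[0,1])$ equals $1_E$ outside a compact subset of $B$, then
\begin{equation}\label{relaxed}
\int_B\Phi_0(\nu)\,d\mu\le\int_{B\cap H}\Phi_0(-Du)+C\kappa\,.
\end{equation}
If $\zeta\in C^1_c(B;[0,1])$ and $F\subset H$ has finite perimeter near the support of $\zeta$, then
\begin{equation}\label{cutoff}
\int\zeta\,\Phi_0(\nu)\,d\mu\le\int_{H\cap\pa^*F}\zeta\,\Phi_0(\nu_F)\,d\H^{n-1}+\lambda\int_{E\Delta F}|\nabla\zeta|+C\kappa\,.
\end{equation}
If moreover $F=H\cap\{x\cdot Y<a\}$ for a Young normal $Y$ of $\Phi_0$, then
\begin{equation}\label{caccioppoli}
\int\zeta\,|\nu-Y|^p\,d\mu\le C\int_{E\Delta F}|\nabla\zeta|+C\kappa\,.
\end{equation}
\end{lemma}

\begin{proof}
Let $v(r)=|E\cap B_{y,r}|$. Comparison with $E\setminus B_{y,r}$ gives $\mu(B_{y,r})\le\lambda^2v'+\lambda\kappa v$ for a.e. $r$, whence the upper bound. By the relative isoperimetric inequality in $H$, $c(n)v^{1-1/n}\le\mu(B_{y,r})+v'$. As $\kappa\le c$, we get $v^{1-1/n}\le Cv'$. If $y\in E^+$, then $v>0$ and we can integrate this inequality. The set $H\setminus E$ is treated in the same way.

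By the coarea formula, some superlevel set $G$ of $u$ has $\Phi_0$-energy in $B\cap H$ at most $\int_{B\cap H}\Phi_0(-Du)$. In proving \eqref{relaxed} we may assume that this energy is less than that of $E$. Then both perimeters are at most $C$, and \eqref{relaxed} follows by comparing $E$ with $G$. The choice $u=(1-\zeta)1_E+\zeta1_F$ and the subadditivity of $\Phi_0$ give \eqref{cutoff}. If $\xi\in\pa\Phi_0(Y)\cap V$, the divergence theorem gives
\[
\int\zeta\,\xi\cdot\nu\,d\mu-\int_{H\cap\pa F}\zeta\,\Phi_0(Y)\,d\H^{n-1}=\int(1_E-1_F)\,\xi\cdot\nabla\zeta\,.
\]
Together with \eqref{cutoff} and \eqref{convex}, this proves \eqref{caccioppoli}.
\end{proof}

From now on we always assume $\kappa\le c$. Given a unit vector $\om\in V$ and $\tau\in[0,1)$, we define the \emph{truncated excess}
\[
\ex_\tau(x,r)=\frac1{r^{n-1}}\int_{B_{x,r}}\psi_\tau(\nu)\,d\mu\,,\qquad\psi_\tau(\nu)=\big((1-\tau)|\nu^\top|-\nu\cdot\om\big)_+\,.
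\]
It decreases with $\tau$, and $\ex_0\le\ex_\tau+C\tau$. The next lemma is the core of the paper.

\begin{lemma}\label{lemma decay}
Let $B$ be a $\kappa$-small interior or boundary ball, let $0<\de\le\tau\le1/4$, and set
\[
b=\ex_\tau(0,1)+\mu\big(B\cap\{|\nu^\top|<\gamma\}\big)\,,\qquad\sigma=\frac1{p(n-1)}\,.
\]
Then $\ex_{\tau+\de}(0,1/4)\le C\de^{-N}(b^{1+\sigma}+\kappa^{1/p})$.
\end{lemma}

\begin{proof}
Since $\ex_{\tau+\de}(0,1/4)\le4^{n-1}b$, we may assume that $0<b\le c\,\de^{N}$, with $c$ and $N$ as required below. Fix $f\in V$ with $|f|\le1-\tau-\de/2$. Then $\de\le|\om+f|\le2$. Set
\[
e=\frac{\om+f}{|\om+f|}\,,\qquad\de'=\frac{\gamma\de}8\,.
\]
From $\nu\cdot(\om+f)\ge\frac\de2|\nu^\top|-\psi_\tau(\nu)$ we get $\nu\cdot e\ge\frac\de4|\nu^\top|-\psi_\tau(\nu)/\de$. Distinguishing whether or not $|\nu^\top|\ge\gamma$, we find
\begin{equation}\label{backward}
\int_B(\nu\cdot e')_-\,d\mu\le\frac b\de\qquad\text{for all unit }e'\in\R^n\text{ with }|e'-e|\le2\de'\,.
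\end{equation}

\medskip
\noindent{\it Step one}: Let $e'$ be a unit vector with $|e'-e|\le\de'$, and let $t>0$. We claim that
\begin{equation}\label{short}
y\in E^-\cap B_{1/2}\,,\quad y+te'\in E^+\cap B_{1/2}\qquad\Longrightarrow\qquad t\le t_0:=C\de^{-2}b^{1/(n-1)}\,.
\end{equation}
Put $r=\de't/4$, $U=B_{y,r}\cap H\setminus E$ and $U'=B_{y+te',r}\cap E$. By \eqref{density},
\[
\int_{B_{te',2r}}|U\cap(U'-z)|\,dz=|U|\,|U'|\ge cr^{2n}\,,
\]
so $|U\cap(U'-z)|\ge cr^n$ for some $z\in B_{te',2r}$. The direction $\hat z=z/|z|$ satisfies $|\hat z-e'|\le4r/t=\de'$. The lines parallel to $z$ which meet $U\cap(U'-z)$ in positive length form a set of $(n-1)$-dimensional measure at least $cr^{n-1}$. Along almost every such line $1_E$ has an upward jump inside the convex set $B\cap H$. By \eqref{jumps} and \eqref{backward}, $cr^{n-1}\le b/\de$. This proves \eqref{short}. By the smallness of $b$ we can assume $t_0<1/16$.

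\medskip
\noindent{\it Step two}: We prove that
\begin{equation}\label{one direction}
\int_{B_{1/4}}(\nu\cdot e)_-^p\,d\mu\le C\de^{-N}\big(b^{1+1/(n-1)}+\kappa\big)\,.
\end{equation}
Let $x\in M\cap B_{1/4}$, let $\pi$ be the orthogonal projection onto $e^\perp$, and set $\rho=\de'/32$ and
\[
Z=\big\{y\in H:\ |\pi(y-x)|<\rho\,,\ |(y-x)\cdot e|<1/8\big\}\subset B_{1/2}\,.
\]
Since $e\in V$, $Z$ is a cylinder with axis $e$. If $y\in Z$ and $\pm(y-x)\cdot e\ge1/16$, then the direction of $\pm(y-x)$ is within $\de'$ of $e$. As $x\in E^+\cap E^-$, \eqref{short} shows that, up to null sets, $E$ misses the top quarter of $Z$ and contains the bottom quarter. Let $F$ be the monotone rearrangement of $E$ in $Z$, as in Lemma \ref{lemma rearrangement}.

Consider the segments of $Z$ parallel to $e$. On a segment where $1_E$ has no upward jump, $E$ and $F$ agree. By \eqref{jumps} and \eqref{backward}, the remaining segments form a set of measure at most $b/\de$. On almost every one of them, by \eqref{short}, the essential supremum of the heights of the points in $E$ exceeds by at most $t_0$ the essential infimum of the heights of the points not in $E$. The sets $E$ and $F$ can differ only between these two heights. Hence
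\[
|(E\Delta F)\cap Z|\le t_0\,b/\de\,.
\]
We apply \eqref{cutoff} with $\zeta(y)=\varphi(\pi(y-x))\,\chi((y-x)\cdot e)$. Here $\varphi$ is supported in $\{|\cdot|<\rho\}$, equals $1$ on $\{|\cdot|\le\rho/2\}$, and has $|\nabla\varphi|\le3/\rho$, while $\chi$ is supported in $(-1/8,1/8)$ and equals $1$ near $[-1/16,1/16]$. By Lemma \ref{lemma rearrangement},
\[
\int_{B_{x,\rho/2}}(\nu\cdot e)_-^p\,d\mu\le C\,\frac{t_0\,b}{\rho\,\de}+C\kappa\,.
\]
Covering $M\cap B_{1/4}$ by at most $C\rho^{-n}$ such balls, we obtain \eqref{one direction}.

\medskip
\noindent{\it Step three}: Let $f$ range over a $\de/4$-net of $\{f\in V:|f|\le1-\tau-\de/2\}$ with at most $C\de^{-n}$ elements. For every $\nu$, some element of the net satisfies $\nu\cdot f\le-(1-\tau-\de)|\nu^\top|$. Thus $\psi_{\tau+\de}(\nu)\le\max_f(\nu\cdot(\om+f))_-$, and \eqref{one direction} gives
\[
\int_{B_{1/4}}\psi_{\tau+\de}(\nu)^p\,d\mu\le C\de^{-N}\big(b^{1+1/(n-1)}+\kappa\big)\,.
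\]
Where $\psi_{\tau+\de}(\nu)>0$ we have $\psi_\tau(\nu)\ge\de|\nu^\top|$, so that $\mu(B\cap\{\psi_{\tau+\de}(\nu)>0\})\le b/(\gamma\de)$. H\"older's inequality completes the proof.
\end{proof}

For interior balls the second term in $b$ vanishes. To estimate it for boundary balls we need to recover the component $\nu\cdot e_1$, on which the truncated excess gives no information. This is done by a quantitative form of Young's law.

\begin{lemma}\label{lemma wall}
Let $B$ be a $\kappa$-small boundary ball, $\Phi_0$ a frozen integrand, and $0<t\le c$. Let $h\mapsto\om_h$ be a Borel map into the unit vectors of $\pa H$ such that
\[
\kappa+\int_B\big|\nu^\top-|\nu^\top|\,\om_{x_1}\big|\,d\mu(x)\le t^{n+1}\,.
\]
Then, for some $h_0$,
\[
\frac1{t^{n-1}}\int_{B_{t/2}}|\nu-Y(\om_{h_0})|\,d\mu\le C\,t^{1/p^2}\,.
\]
\end{lemma}

\begin{proof}
Let $D_r$ be the ball of radius $r$ about the origin of $\R^{n-1}$, and let $E_h\subset\R^{n-1}$ be the slice of $E$ at $x_1=h$. By \eqref{slices} and Lemma \ref{lemma halfspaces}(i), for a.e. $h\in(0,1/2)$ there is a half-space $P_h\subset\R^{n-1}$ with outer normal $\om_h$ such that
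\[
|(E_h\Delta P_h)\cap D_{1/4}|\le d(h)\,,\qquad\text{where}\quad\int_0^{1/2}d(h)\,dh\le Ct^{n+1}\,.
\]
Choose such an $h_0\in(t,2t)$ with $d(h_0)\le Ct^n$ which is also a Lebesgue point of $h\mapsto1_{E_h}\in L^1(D_{1/2})$. Let $Y=Y(\om_{h_0})$, and let $F$ be the intersection of $H$ with the half-space of outer normal $Y$ for which $F_{h_0}=P_{h_0}$. Set $Q_r=(0,h_0)\times D_r$, and let $1/64\le r\le1/8$.

We use \eqref{cutoff} and \eqref{caccioppoli} with $\zeta=\varphi(x^\top)\chi(x_1)$, where $\varphi$ is a cut-off between $D_r$ and $D_{2r}$, and $\chi$ tends to $1_{(0,h_0)}$ on $(0,\infty)$. In the limit the term containing $\chi'$ contributes at most $Cd(h_0)$. By \eqref{young}, $\H^{n-1}(Q_{1/4}\cap\pa F)\le Ct$. Therefore
\begin{equation}\label{strip one}
\mu(Q_{1/8})\le Ct\,,\qquad\int_{Q_r}|\nu-Y|^p\,d\mu\le C\,|(E\Delta F)\cap Q_{2r}|+Ct^n\,.
\end{equation}
With $a$ as in \eqref{young}, the vector $w=e_1-a\,\om_{h_0}$ is orthogonal to $Y$, and $|w|\le\lambda^2$. As $t\le c$, the segments parallel to $w$ joining $Q_r$ to $\{x_1=h_0\}$ stay in $Q_{2r}$. Along them $1_F$ is constant, while $|D_w1_E|\le\lambda^2|\nu-Y|\,\mu$ in $H$. Hence, for a.e. $h\in(0,h_0)$,
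\begin{equation}\label{strip two}
|(E_h\Delta F_h)\cap D_r|\le Ct^n+C\int_{Q_{2r}}|\nu-Y|\,d\mu\,.
\end{equation}
With $r=1/16$ this gives $|(E\Delta F)\cap Q_{1/16}|\le Ct^2$. By \eqref{strip one}, $\int_{Q_{1/32}}|\nu-Y|^p\,d\mu\le Ct^2$. By H\"older's inequality and $\mu(Q_{1/8})\le Ct$, \eqref{strip two} with $r=1/64$ then gives
\[
|(E_h\Delta F_h)\cap D_{1/64}|\le Ct^{1+1/p}\,.
\]
We apply Lemma \ref{lemma halfspaces}(ii) to $P_h$ and $F_h$ and find
\[
|(E_h\Delta F_h)\cap D_t|\le d(h)+Ct^{n-2}\big(d(h)+t^{1+1/p}\big)\,.
\]
Integration over $h\in(0,t)$ yields $|(E\Delta F)\cap B_t|\le Ct^{n+1/p}$. By \eqref{caccioppoli}, $\int_{B_{t/2}}|\nu-Y|^p\,d\mu\le Ct^{n-1+1/p}$, and we conclude by H\"older's inequality.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop eps}]
We take $B_{x,r}=B$ and $\Phi_0=\Phi(0,\cdot)$. Since $s\le1/(2\lambda)$, every constant $c$ is at least $s^N$. All the small parameters chosen below, with the exception of $\kappa$, are bounded from below by $s^N$.

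\medskip
\noindent{\it Step one}: We describe the iteration. Let $\tau_0\le1/8$ and $\theta\le1/4$, and suppose that at some $y\in B_{1/2}$
\begin{equation}\label{recursion}
\ex_{\tau+\de}(y,\theta r)\le C_1\,\de^{-N_1}\big(\ex_\tau(y,r)^{1+\sigma}+(\kappa r^\beta)^{1/p}\big)
\end{equation}
whenever $r\le1/2$ and $0<\de\le\tau\le2\tau_0$. Set
\[
\de_k=\frac{\tau_0}{(k+2)^2}\,,\qquad\tau_{k+1}=\tau_k+\de_k\le2\tau_0\,,\qquad b_k=\ex_{\tau_k}(y,\theta^k/2)\,.
\]
Let $N_2=2N_1/\sigma$, and let $\e_0>0$ satisfy $C_1\tau_0^{-N_1}\e_0^\sigma\le2^{-N_2-1}$. If $b_k\le\e_0(k+2)^{-N_2}$, then
\[
b_{k+1}\le\frac{\e_0}2\,(k+3)^{-N_2}+C_1\tau_0^{-N_1}(k+2)^{2N_1}(\kappa\,\theta^{k\beta})^{1/p}\le\e_0\,(k+3)^{-N_2}\,,
\]
provided $\kappa$ is small enough, independently of $k$. Hence $\ex_0(0,1)\le2^{1-n-N_2}\e_0$ implies
\begin{equation}\label{iterated}
\ex_{2\tau_0}(y,r)\le\theta^{1-n}\e_0\quad\text{for all }r\le1/2\,,\qquad\lim_{r\to0^+}\ex_{2\tau_0}(y,r)=0\,.
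\end{equation}

\medskip
\noindent{\it Step two}: Let $B$ be an interior ball. By Lemma \ref{lemma decay}, \eqref{recursion} holds at every $y\in B_{1/2}$ with $\theta=1/4$ and $\tau_0=s^2/4$. At $y\in\pa^*E$, the limit in \eqref{iterated} is a positive multiple of $\psi_{2\tau_0}(\nu(y))$, and its vanishing means that $|\nu(y)-\om|^2\le4\tau_0$. Thus
\begin{equation}\label{interior}
\ex_0(0,1)\le s^N\qquad\Longrightarrow\qquad|\nu-\om|\le s\quad\text{on }B_{1/2}\cap\pa^*E\,.
\end{equation}
Since $\psi_0(\nu)\le|\nu-\om|$, the interior case follows by H\"older's inequality.

\medskip
\noindent{\it Step three}: Let now $B$ be a boundary ball, $\om\in\pa H$ a unit vector, and $Y=Y(\om)$. We claim that there are $L\in[4,s^{-N}]$ and $\tau_0,\e_1\in[s^N,1/8]$ such that, if $x\in H\cap\pa^*E$ and $B_{x^\top,Lx_1}\subset B$, then
\begin{equation}\label{pointwise}
\ex_{2\tau_0}(x^\top,Lx_1)\le\e_1\qquad\Longrightarrow\qquad|\nu(x)-Y|\le s\,.
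\end{equation}
Put $t=4/L$ and rescale $B_{x^\top,Lx_1}$ to $B$. Then $x$ becomes $te_1/4$, and $\Phi_0$ is still a frozen integrand. Since $|\nu^\top-|\nu^\top|\om|^2\le2\psi_0(\nu)$, the integral in the hypothesis of Lemma \ref{lemma wall}, with $\om_h\equiv\om$, is at most $C(\e_1+\tau_0)^{1/2}$. The lemma thus applies if $\e_1=\tau_0=c\,t^{2n+2}$ and $\kappa$ is small. The interior ball $B_{te_1/4,t/4}$ lies in $B_{t/2}$, so its excess $\ex_0$ relative to the direction $Y$ is at most $Ct^{1/p^2}$. If $t$ is a suitable power of $s$, \eqref{interior} applies to this ball and gives \eqref{pointwise}.

\medskip
\noindent{\it Step four}: Let $y\in\pa H\cap B_{1/2}$, $r\le1/2$ and $\tau\le2\tau_0$. Suppose that $x\in B_{y,r/(10L)}\cap H\cap\pa^*E$ and $|\nu(x)^\top|<\gamma$. By \eqref{young}, $|\nu(x)-Y|>\gamma\ge s$, so \eqref{pointwise} forces $\ex_\tau(x^\top,Lx_1)>\e_1$. The ball $B_{x^\top,Lx_1}$ contains $x$, and its five-fold enlargement lies in $B_{y,r}$. By Vitali's covering lemma and the upper density bound,
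\[
\mu\big(B_{y,r/(10L)}\cap\{|\nu^\top|<\gamma\}\big)\le\frac C{\e_1}\int_{B_{y,r}}\psi_\tau(\nu)\,d\mu\,.
\]
Lemma \ref{lemma decay}, applied in $B_{y,r/(10L)}$, now gives \eqref{recursion} with $\theta=1/(40L)$ and $C_1\le s^{-N}$. We use step one with $\e_0\le\theta^{n-1}\e_1$. By \eqref{iterated} and \eqref{pointwise},
\begin{equation}\label{boundary}
\ex_0(0,1)\le s^N\qquad\Longrightarrow\qquad|\nu-Y(\om)|\le s\quad\text{on }B_{1/(2L)}\cap H\cap\pa^*E\,.
\end{equation}

\medskip
\noindent{\it Step five}: Suppose finally that $B$ is a boundary ball and $\int_B|\nu-\mathbf n(x_1)|^p\,d\mu\le2\e$. Let $\om_h$ be the direction of $\mathbf n(h)^\top$, or $e_n$ if this vector is zero. Then $|\nu^\top-|\nu^\top|\om_{x_1}|\le2|\nu-\mathbf n(x_1)|$. So Lemma \ref{lemma wall} applies with any $t\le c$ such that $\kappa+C\e^{1/p}\le t^{n+1}$. For $\om=\om_{h_0}$ we have $\psi_0(\nu)\le2|\nu-Y(\om)|$, and therefore $\ex_0(0,t/2)\le Ct^{1/p^2}$. We choose first $t$ and then $\e\le t/(4L)$ as sufficiently high powers of $s$, and apply \eqref{boundary} in $B_{t/2}$.
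\end{proof}

We turn to the second proposition, which is where \eqref{smooth} enters.

\begin{proof}[Proof of Proposition \ref{prop translation}]
Let $x=0$ and $\Phi_0=\Phi(0,\cdot)$. For $z\in V\cap B_{2r}$, the map $f_z(y)=y+\zeta(y)z$ is a diffeomorphism of $\R^n$ which preserves $B$ and $H$. We have
\[
{\rm cof}(\nabla f_z)\,\nu=\nu+w_z\,,\qquad w_z=(z\cdot\nabla\zeta)\,\nu-(z\cdot\nu)\,\nabla\zeta\,,
\]
so that $w_{-z}=-w_z$ and $|w_z|\le4r|\nabla\zeta|\le1/2$. Let $\langle\cdot\rangle$ denote the average over $z\in V\cap B_{2r}$. By \eqref{smooth},
\begin{equation}\label{cost}
\Big\langle\int_B\Phi_0(\nu+w_z)\,d\mu\Big\rangle\le\int_B\Phi_0(\nu)\,d\mu+Cr^q\int|\nabla\zeta|^q\,d\mu\,.
\end{equation}
Set $u=\langle1_{f_z(E)}\rangle$, and write $-Du=\bar\nu\,|Du|$ in $B\cap H$, with $\bar\nu$ a Borel unit vector field defined everywhere. By the change of variables formula \cite[Proposition 17.1]{Mag12},
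\[
\int_{B\cap H}\Phi_0(-Du)=-\int_{B\cap H}\xi(\bar\nu)\cdot dDu=\Big\langle\int_B\xi(\bar\nu\circ f_z)\cdot(\nu+w_z)\,d\mu\Big\rangle\,.
\]
We subtract this identity from \eqref{cost} and use \eqref{relaxed}, to find
\[
\Big\langle\int_B\Phi_0(\nu+w_z)-\xi(\bar\nu\circ f_z)\cdot(\nu+w_z)\,d\mu\Big\rangle\le Cr^q\int|\nabla\zeta|^q\,d\mu+C\kappa\,.
\]
The integrand is non-negative. On $B_{y_i,r}$ we have $w_z=0$ and $f_z(y)=y+z$, so there it is at least $|\nu(y)-\bar\nu(y+z)|^p/\lambda$, by \eqref{convex}. For $y\in B_{y_i,r}$ we keep only the values $z=y_i-y^\top+v$ with $v\in V\cap B_r$. By Fubini's theorem,
\[
\Big\langle\int_{B_{y_i,r}}|\nu(y)-\bar\nu(y+z)|^p\,d\mu\Big\rangle\ge2^{-n}\inf_v\int_{B_{y_i,r}}|\nu(y)-\bar\nu(y_i+v+y-y^\top)|^p\,d\mu\,.
\]
The last vector field is invariant under translations of $y$ by $V$, so the right-hand side is at least $2^{-n}r^{n-1}\osc(y_i,r)$. The balls $B_{y_i,r}$ have bounded overlap, and we conclude by summing over $i$.
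\end{proof}

\begin{proof}[Proof of Theorem \ref{thm main}]
For $s\in(0,\gamma]$, let $\Sigma^s$ be the set of those $x\in M$ which have no neighborhood where $|\nu-Y|\le s$ on $H\cap\pa^*E$ for some unit vector $Y$. If $x\in\pa H$, we only allow vectors $Y$ whose projection onto $\pa H$ has length at least $2\gamma$.

If $x\in M\setminus\Sigma^s$, then $\nu\cdot e\ge\gamma$ near $x$ for a unit vector $e$, which can be taken in $\pa H$ if $x\in\pa H$. In a convex set $B_{x,r}\cap H$, the function $1_E$ is then non-increasing in all directions within $\gamma$ of $e$, so $x$ is a Lipschitz point. Thus $\Sigma_A^\Lip(E)\subset\Sigma^s$. We fix $s$, and let $\e=s^N$ be given by Proposition \ref{prop eps}.

\medskip
\noindent{\it Step one}: Let $B$ be a $\kappa$-small interior or boundary ball. Consider the decreasing sequence of sets
\[
S_j=\big\{y\in V\cap B_{1/2}:\ {\rm dist}(y,\Sigma^s)<\e\,2^{-j}\big\}\,,
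\]
and let $m_j$ be the largest number of points of $S_j$ at mutual distance at least $2^{-j}$. We claim that there are $d$ and $A_0$ such that, for every $k_0$ and for $\kappa$ small enough depending also on $k_0$,
\begin{equation}\label{count}
m_k\le A_0\,2^{kd}\qquad\text{for all }k\le k_0\,.
\end{equation}
Here $d=n-2$ if $q=1$, while $d=n-1-q-1/J$ with $J\le s^{-N(n,p,q)}$ if $q>1$.

By Proposition \ref{prop eps} and \eqref{young}, $\osc(y,2^{-k})>\e$ for all $y\in S_k$, $k\ge1$. Set $a_k=m_k\,2^{-k(n-1-q)}$. Proposition \ref{prop translation} gives
\begin{equation}\label{capacity}
a_k\le\frac C\e\Big(\int|\nabla\zeta|^q\,d\mu+2^{kq}\kappa\Big)
\end{equation}
whenever $\zeta\in C^1_c(B;[0,1])$ equals $1$ on $I_{2^{-k}}(S_k)$ and $|\nabla\zeta|\le2^k/8$. We also have the trivial bound $m_k\le C(n)2^{kn}$. If $q=1$, \eqref{count} follows by using a fixed cut-off between $B_{3/4}$ and $B$.

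Let $q>1$, let $J\ge12$ be an integer, and let $k\ge J+3$ with $S_k\neq\emptyset$. For $k-J\le j<k$ choose $\zeta_j\in C^1_c(I_{2^{-j}}(S_k);[0,1])$ with $\zeta_j=1$ on $I_{2^{-j-1}}(S_k)$ and $|\nabla\zeta_j|\le3\cdot2^j$. The sets $\{\nabla\zeta_j\ne0\}$ are disjoint, so $\zeta=J^{-1}\sum_j\zeta_j$ is admissible in \eqref{capacity}. As $S_k\subset S_j$, we have $\mu(I_{2^{-j}}(S_k))\le Cm_j2^{-j(n-1)}$. Hence
\[
a_k\le\frac C\e\Big(J^{1-q}\max_{k-J\le j<k}a_j+2^{kq}\kappa\Big)\,.
\]
Let $J\ge12$ be the least integer with $CJ^{1-q}/\e\le1/4$; then $J\le s^{-N(n,p,q)}$. Choose $A_0=A_0(n,J)\ge1$ so that $a_j\le A_02^{-j/J}$ for $j\le J+2$. If this bound holds for all $j<k$, where $k\le k_0$, then
\[
a_k\le\frac{A_0}2\,2^{-k/J}+\frac C\e\,2^{kq}\kappa\le A_0\,2^{-k/J}
\]
for $\kappa$ small enough. This proves \eqref{count}.

\medskip
\noindent{\it Step two}: We show that, for every $d'>d$, the set $K\cap\Sigma^s$ can be covered by $O(r^{-d'})$ sets of diameter at most $r$. Given $k_0$, take $\kappa$ as in step one. Take $R_0$ so that all balls of radius at most $R_0$ centered in $I_{R_0}(K)\cap\cl(H)$ are $\kappa$-small. Let $X\subset K\cap\Sigma^s$ have diameter at most $R/8$, with $R\le R_0$, and rescale so that $R=1$. We split $X$ into
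\begin{gather*}
X_0=X\cap\{x_1\ge\e/2\}\,,\qquad X_{k_0}=X\cap\{x_1<\e2^{-k_0}\}\,,\\
X_j=X\cap\{\e2^{-j-1}\le x_1<\e2^{-j}\}\,,\qquad0<j<k_0\,,
\end{gather*}
with $X=X_0$ if $H=\R^n$.

If $j\ge1$ and $X_j\ne\emptyset$, consider the unit boundary ball centered at the projection of a point of $X_j$. The projection of $X_j$ onto $\pa H$ lies in the corresponding set $S_j$. By \eqref{count}, $X_j$ is covered by at most $A_02^{jd}$ balls of radius $2^{1-j}$. The same is obvious for $j=0$.

For $j<k_0$ put $\rho_j=\e2^{-j-1}$. Then $X_j$ is covered by at most $C\e^{-n}A_02^{jd}$ balls $B_{x,\rho_j/2}$ with $x\in X_j$, and each $B_{x,\rho_j}$ is an interior ball. By \eqref{count} with $k=k_0-j$, each set $\Sigma^s\cap B_{x,\rho_j/2}$ is covered by at most $A_02^{(k_0-j)d}$ balls of radius $2^{-k_0}$.

Summing over $j$ and scaling back, $X$ is covered by at most $A_1k_02^{k_0d}$ sets of diameter at most $2^{-k_0}R/8$, where $A_1$ does not depend on $k_0$. We fix $k_0$ with $A_1k_0\le2^{k_0(d'-d)}$ and iterate, starting from a finite cover of $K\cap\Sigma^s$. This proves the assertion; when $d'<0$ it says that the set is empty. Consequently
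\[
|I_r(K\cap\Sigma^s)|=O(r^{n-d'})\,.
\]
For $s=\gamma$ this gives (i), since any $\eta<1/J$ is allowed when $q>1$, and $\gamma\ge(2\lambda)^{-2}$.

\medskip
\noindent{\it Step three}: Let $q>1$. By step two, $\bigcup_{j\ge1}\Sigma^{\gamma/j}$ is $\H^{n-1-q}$-null. At every other point $x\in M$ the normal has a limit $\nu(x)$. If $x\in\pa H$, then $\osc(x,r)\to0$, so by Proposition \ref{prop eps} $\nu(x)$ lies in the closed set of Young normals of $\Phi(x,\cdot)$. By \eqref{smooth}, $\Phi(x,\cdot)$ is differentiable away from the origin, so $\nabla\Phi(x,\nu(x))\cdot e_1=0$. If $n=3$ and $q=2$, the exceptional set is empty. Then $M$ is locally a Lipschitz graph whose normal is continuous up to $\pa H$. This proves (ii).

\medskip
\noindent{\it Step four}: Let $p=q=2$. It suffices to show that $\liminf_{r\to0}\osc(x,r)=0$ at every Lipschitz point $x$. Indeed, by Proposition \ref{prop eps} the normal is then continuous on the relatively open set of Lipschitz points.

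We may assume that $x=0$ and that $E$ is locally the subgraph of a Lipschitz function $u$ in the direction $e_n$. Along a sequence $r_i\to0$, the functions $u(r_i\,\cdot)/r_i$ converge locally uniformly to a Lipschitz function $u_0$ on $\Omega$. Here $\Omega=\R^{n-1}$ in the interior case, and $\Omega=\{y_1>0\}$ in the boundary case. Let $f(z)=\Phi(0,(-z,1))$. By \eqref{cutoff} and lower semicontinuity, $u_0$ minimizes $\int_\Omega f(\nabla u_0)$ under Lipschitz perturbations with bounded support, which need not vanish on $\pa\Omega$. By \eqref{convex} and \eqref{smooth}, on bounded sets $f$ is uniformly convex and $\nabla f$ is Lipschitz.

Let $z$ be such that $\Omega+z=\Omega$, and put
\[
v=u_0(\cdot+z)-u_0\,,\qquad T=\nabla f(\nabla u_0(\cdot+z))-\nabla f(\nabla u_0)\,.
\]
Then $\int_\Omega T\cdot\nabla\varphi=0$ for all Lipschitz $\varphi$ with bounded support. Moreover, $T\cdot\nabla v\ge|\nabla v|^2/C'$ and $|T|\le C'|\nabla v|$ for some constant $C'$. After an even reflection across $\pa\Omega$, De Giorgi's oscillation estimate \cite{DG57} applies to $v$ on every ball of $\R^{n-1}$. As $v$ is bounded, it is constant.

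In the interior case $u_0$ is therefore linear. In the boundary case $\nabla u_0=(g(y_1),z_0)$ with $z_0$ constant. The Euler--Lagrange equation then gives $\pa_1f(g,z_0)=0$ a.e., so $g$ is constant by strict convexity. In both cases the subgraph of $u_0$ is bounded by a hyperplane whose normal is a Young normal of $\Phi(0,\cdot)$. By \eqref{caccioppoli}, $\osc(0,r_i/2)\to0$. This proves (iii).
\end{proof}

\appendix

\section{Slices and rearrangements of sets of finite perimeter}

We have used two classical slicing formulas. Let $E$ have finite perimeter in an open set $U$, and let $e$ be a unit vector. For $y\in e^\perp$, let $j(y)$ be the number of upward jumps of $t\mapsto1_E(y+te)$ inside $U$. Then, see \cite[Section 3.11]{AFP00},
\begin{equation}\label{jumps}
\int_{U\cap\pa^*E}(\nu_E\cdot e)_-\,d\H^{n-1}=\int_{e^\perp}j(y)\,dy\,.
\end{equation}
Next, let $\nu^\top$ be the projection of $\nu_E$ onto $e_1^\perp$. For a.e. $h$ the slice $E_h$ has finite perimeter in $U_h$, with normal $\nu^\top/|\nu^\top|$, and for Borel $g\ge0$
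\begin{equation}\label{slices}
\int_{U\cap\pa^*E}g\,|\nu^\top|\,d\H^{n-1}=\int_\R dh\int_{U_h\cap\pa^*E_h}g(h,\cdot)\,d\H^{n-2}\,;
\end{equation}
see \cite[Chapter 18]{Mag12}.

\begin{lemma}\label{lemma rearrangement}
Let $Z=\Omega\times(-2a,2a)$, with $\Omega\subset\R^{n-1}$ bounded and open. Let $e$ be the vertical direction and $\pi$ the projection onto $\Omega$. Let $E$ have finite perimeter in $Z$, with $\Omega\times(-2a,-a)\subset E\cap Z\subset\Omega\times(-2a,a)$. Define its monotone rearrangement by
\[
F=\{(y,t)\in Z:t<u(y)\}\,,\qquad u(y)=-2a+\int_{-2a}^{2a}1_E(y,t)\,dt\,.
\]
Then $F$ has finite perimeter in $Z$. For $\Phi_0\in\U_*(\lambda,p,q)$ and every bounded Borel function $\varphi\ge0$ depending only on $y$,
\[
\int_{Z\cap\pa^*E}\varphi\,\Phi_0(\nu_E)-\int_{Z\cap\pa^*F}\varphi\,\Phi_0(\nu_F)\ge\frac1\lambda\int_{Z\cap\pa^*E}\varphi\,(\nu_E\cdot e)_-^p\,.
\]
\end{lemma}

\begin{proof}
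Test $D1_E$ with functions which do not depend on $t$ near $[-a,a]$. This shows that $u\in BV(\Omega)$, and that $\pi$ pushes $\nu_E\,\H^{n-1}\llcorner(Z\cap\pa^*E)$ forward to the vector measure $m=(-Du,\mathcal L^{n-1})$. By \cite[Theorem 14.6]{Giu84}, the perimeter of the subgraph $F$ in $Z$ equals $|m|(\Omega)$. The same test shows that $\nu_F\,\H^{n-1}\llcorner(Z\cap\pa^*F)$ is also pushed forward to $m$.

Write $m=\bar\nu\,|m|$, where $\bar\nu$ is a Borel unit vector field with $\bar\nu\cdot e\ge0$ everywhere. The integral of $\nu_F\cdot(\bar\nu\circ\pi)$ over $Z\cap\pa^*F$ equals $|m|(\Omega)$, so $\nu_F=\bar\nu\circ\pi$ a.e. Therefore
\[
\int_{Z\cap\pa^*F}\varphi\,\Phi_0(\nu_F)=\int_\Omega\varphi\,\xi(\bar\nu)\cdot dm=\int_{Z\cap\pa^*E}\varphi\,\xi(\bar\nu\circ\pi)\cdot\nu_E\,.
\]
We conclude by \eqref{convex}, since $|\nu_E-\bar\nu\circ\pi|\ge(\nu_E\cdot e)_-$.
\end{proof}

\begin{lemma}\label{lemma halfspaces}
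{\rm (i)} If $G$ has finite perimeter in $D_{1/2}\subset\R^{n-1}$ and $\om$ is a unit vector, then some half-space $P$ with outer normal $\om$ satisfies
\[
|(G\Delta P)\cap D_{1/4}|\le C(n)\int_{D_{1/2}\cap\pa^*G}|\nu_G-\om|\,d\H^{n-2}\,.
\]
{\rm (ii)} If $P,P'\subset\R^{n-1}$ are half-spaces and $t\le1/128$, then
\[
|(P\Delta P')\cap D_t|\le C(n)\,t^{n-2}\,|(P\Delta P')\cap D_{1/64}|\,.
\]
\end{lemma}

\begin{proof}
(i) Let $\alpha$ be the integral on the right. Let $Z$ be the cylinder centered at the origin with axis $\om$, radius $1/4$ and height $1/2$, so that $D_{1/4}\subset Z\subset D_{1/2}$. Let $g=g(y\cdot\om)$ be the average of $1_G$ over the cross-sections of $Z$. The derivatives of $1_G$ orthogonal to $\om$ have mass at most $\alpha$, so Poincar\'e's inequality gives $\|1_G-g\|_{L^1(Z)}\le C(n)\alpha$. The positive part of $D_\om1_G$ also has mass at most $\alpha$, so $g$ is uniformly within $C(n)\alpha$ of a non-increasing function $\tilde g$. Take $P$ with $P\cap Z=\{\tilde g>1/2\}$ up to a null set, and note that $|1_G-1_P|\le2|1_G-\tilde g|$ a.e. on $Z$.

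(ii) Let $\alpha=|(P\Delta P')\cap D_{1/64}|$ and $y\in(P\Delta P')\cap D_t$. One of the two half-spaces fills at least half of the ball of radius $1/128$ about $y$, and the other fills at most half of it. For $P$, the deviation from one half is at least $c(n)\min\{1,{\rm dist}(y,\pa P)\}$. Hence $\min\{1,{\rm dist}(y,\pa P)\}\le C(n)\alpha$. If $C(n)\alpha\ge1$ the claim is trivial. Otherwise $(P\Delta P')\cap D_t$ lies in a slab of width $2C(n)\alpha$.
\end{proof}

\begin{thebibliography}{DRNY26}

\bibitem[AFP00]{AFP00} L. Ambrosio, N. Fusco, and D. Pallara. {\em Functions of bounded variation and free discontinuity problems}. Oxford University Press, 2000.

\bibitem[ANP02]{ANP02} L. Ambrosio, M. Novaga, and E. Paolini. Some regularity results for minimal crystals. {\em ESAIM Control Optim. Calc. Var.}, 8:69--103, 2002.

\bibitem[Bel25]{Bel25} C. Bellettini. Extensions of Schoen--Simon--Yau and Schoen--Simon theorems via iteration \`a la De Giorgi. {\em Invent. Math.}, 240, 2025.

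\bibitem[Caf89]{Caf89} L. A. Caffarelli. A Harnack inequality approach to the regularity of free boundaries. II. Flat free boundaries are Lipschitz. {\em Comm. Pure Appl. Math.}, 42:55--78, 1989.

\bibitem[CEL24]{CEL24} O. Chodosh, N. Edelen, and C. Li. Improved regularity for minimizing capillary hypersurfaces. arXiv:2401.08028.

\bibitem[CSV19]{CSV19} E. Cinti, J. Serra, and E. Valdinoci. Quantitative flatness results and $BV$-estimates for stable nonlocal minimal surfaces. {\em J. Differential Geom.}, 112:447--504, 2019.

\bibitem[DG57]{DG57} E. De Giorgi. Sulla differenziabilit\`a e l'analiticit\`a delle estremali degli integrali multipli regolari. {\em Mem. Accad. Sci. Torino}, 3:25--43, 1957.

\bibitem[DPM15]{DPM15} G. De Philippis and F. Maggi. Regularity of free boundaries in anisotropic capillarity problems and the validity of Young's law. {\em Arch. Ration. Mech. Anal.}, 216:473--568, 2015.

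\bibitem[DPM17]{DPM17} G. De Philippis and F. Maggi. Dimensional estimates for singular sets in geometric variational problems with free boundaries. {\em J. Reine Angew. Math.}, 725:217--234, 2017. arXiv:1407.4834.

\bibitem[DR26]{DR26} A. De Rosa. Lectures on existence and regularity of anisotropic minimal surfaces. arXiv:2608.10275.

\bibitem[DRNY26]{DRNY26} A. De Rosa, R. Neumayer, and H. Yu. Singular set estimates in quasilinear Alt--Caffarelli problems. arXiv:2610.34986.

\bibitem[DSS10]{DSS10} D. De Silva and O. Savin. Minimizers of convex functionals arising in random surfaces. {\em Duke Math. J.}, 151:487--532, 2010.

\bibitem[Fig17]{Fig17} A. Figalli. Regularity of codimension-1 minimizing currents under minimal assumptions on the integrand. {\em J. Differential Geom.}, 106:371--391, 2017.

\bibitem[Giu84]{Giu84} E. Giusti. {\em Minimal surfaces and functions of bounded variation}. Birkh\"auser, 1984.

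\bibitem[LT79]{LT79} J. Lindenstrauss and L. Tzafriri. {\em Classical Banach spaces II}. Springer, 1979.

\bibitem[Mag12]{Mag12} F. Maggi. {\em Sets of finite perimeter and geometric variational problems}. Cambridge University Press, 2012.

\bibitem[Moo20]{Moo20} C. Mooney. Minimizers of convex functionals with small degeneracy set. {\em Calc. Var. Partial Differential Equations}, 59, 2020.

\bibitem[Mor91]{Mor91} F. Morgan. The cone over the Clifford torus in $\R^4$ is $\Phi$-minimizing. {\em Math. Ann.}, 289:341--354, 1991.

\bibitem[SSA77]{SSA77} R. Schoen, L. Simon, and F. J. Almgren, Jr. Regularity and singularity estimates on hypersurfaces minimizing parametric elliptic variational integrals. I, II. {\em Acta Math.}, 139:217--265, 1977.

\bibitem[SV13]{SV13} O. Savin and E. Valdinoci. Regularity of nonlocal minimal cones in dimension 2. {\em Calc. Var. Partial Differential Equations}, 48:33--39, 2013.

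\bibitem[Whi86]{Whi86} B. White. A regularity theorem for minimizing hypersurfaces modulo $p$. {\em Proc. Sympos. Pure Math.}, 44:413--427, 1986.

\end{thebibliography}

\end{document}
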